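\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\bar\nabla}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\textbf{Entire hypersurfaces of constant scalar curvature\\
in anti-de Sitter space}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, in every dimension, which achronal spheres at the boundary of
anti-de Sitter space bound an entire admissible spacelike hypersurface of
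constant scalar curvature. The answer is an integral condition on the null
segments in the sphere, and the hypersurface is unique. The main analytic
step is a purely interior curvature estimate in Lorentzian manifolds, obtained
from a nonlinear comparison function and a Pogorelov estimate.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a spacelike hypersurface in a time-oriented Lorentzian
manifold of dimension $n+1\ge3$, with future unit normal $\nu$, shape operator
$A=\bn\nu$, principal curvatures $\kappa_1\ge\dots\ge\kappa_n$, and $H=\tr A$.
It is \emph{admissible} if $H>|A|$, that is, if $\kappa$ lies in the
G{\aa}rding cone $\Gamma_2$. For $\psi>0$ we study the equation
\begin{equation}\label{eq:main}
 2\sigma_2(\kappa)=H^2-|A|^2=\psi^2,\qquad H>0.
\end{equation}
Our main ambient space is the simply connected anti-de Sitter space
\[
 \mathrm{AdS}=S^n_+\times\R,\qquad
 \bar g=x_0^{-2}(g_{S^n}-dt^2),\qquad
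 S^n_+=\{x\in S^n:x_0>0\}.
\]
There $\Sigma$ has scalar curvature $-n(n-1)-2\sigma_2$. Up to time reversal,
\eqref{eq:main} with constant $\psi$ therefore describes all connected
spacelike hypersurfaces of constant scalar curvature below $-n(n-1)$.
An \emph{entire graph} is the graph of a smooth $u:S^n_+\to\R$ with $|Du|<1$.
It has a $1$-Lipschitz boundary value $\phi$ on the equator $S^{n-1}$, whose
graph $\Lambda$ is an achronal sphere. The asymptotic Plateau problem asks
for an entire solution with a given $\phi$.

For maximal hypersurfaces this problem was solved by Bonsante--Schlenker
\cite{BSch} and Seppi--Smith--Toulisse \cite{SST}. Constant mean curvature was
treated by Andersson--Barbot--B\'eguin--Zeghib \cite{ABBZ} in the cocompact
case and by Trebeschi \cite{Tre} in general. For \eqref{eq:main} with $n=2$,
the corresponding theorems are due to Barbot--B\'eguin--Zeghib \cite{BBZ} and
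Bonsante--Seppi \cite{BSep}. In Minkowski space, the scalar curvature problem
was solved in higher dimensions by Bayard--Seppi \cite{BaySep}, following
Bayard \cite{Bay06} and Smith \cite{Smith}. To our knowledge, the anti-de
Sitter problem has remained open for every $n\ge3$. We give a necessary and
sufficient condition for its solvability.

For $y\in S^{n-1}$ and a unit tangent vector $\zeta\in S^{n-2}$ at $y$, let
\[
 \ell_y(\zeta)=\max\{r\in[0,\pi]:\phi(y\cos r+\zeta\sin r)=\phi(y)-r\}.
\]
This is the length of the past null segment in $\Lambda$ that starts over $y$
in the direction $\zeta$. With $1/0=\infty$, the condition is
\begin{equation}\label{eq:criterion}
 \int_{S^{n-2}}\frac{d\zeta}{\ell_y(\zeta)}=\infty
 \qquad\text{for every }y\in S^{n-1}.
\end{equation}
Write $d$ for spherical distance. The past horizon of $\Lambda$ is the graph
of $u^-(x)=\max_y\{\phi(y)-d(x,y)\}$.

\begin{theorem}\label{thm:main}
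Let $n\ge2$, and let $\phi:S^{n-1}\to\R$ be $1$-Lipschitz.
\begin{enumerate}
\item[(i)] If \eqref{eq:criterion} holds, then for every constant $\psi>0$
there is exactly one entire graph $u_\psi$ that solves \eqref{eq:main} and has
boundary value $\phi$.
\item[(ii)] In this case $u_\psi$ is continuous and strictly decreasing in
$\psi$, and the graphs foliate $\{u^-<t<u_0\}$, where
$u_0=\lim_{\psi\to0}u_\psi$. Every totally geodesic entire graph with boundary
value at most $\phi$ lies on or below $u_0$.
\item[(iii)] If \eqref{eq:criterion} fails, then no admissible entire graph
has boundary value $\phi$.
\end{enumerate}
\end{theorem}

\begin{remark}[Special cases]
Condition \eqref{eq:criterion} holds if $\Lambda$ contains no null segment.
For $n=2$ it excludes exactly two past null segments with a common upper
endpoint. These are the sawteeth at which the surfaces of \cite{BSep} acquire
lightlike triangles. By uniqueness, the leaves are invariant under all
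isometries preserving $\Lambda$ and the time orientation. A maximal globally
hyperbolic Cauchy compact anti-de Sitter spacetime is a quotient of the domain
of dependence determined by its limit set $\Lambda$ \cite{Mess,ABBZ}. Under
\eqref{eq:criterion}, the leaves descend to Cauchy hypersurfaces, and they
cover the past of the convex core. This extends the anti-de Sitter theorem of
\cite{BBZ} to all dimensions. In the noncompact case we make no claim that the
induced metrics are complete.
\end{remark}

Smoothness rests on a local estimate valid in any spacetime. Every Lorentzian
metric can be written locally as
\begin{equation}\label{eq:metric}
 \bar g=e^{2\varphi(x,t)}\bigl(-dt^2+\gamma_{ij}(x,t)\,dx^idx^j\bigr).
\end{equation}
A jet $(x,z,p)$ is \emph{spacelike} if $\gamma^{ij}(x,z)p_ip_j<1$.

\begin{theorem}\label{thm:interior}
Let $n\ge2$, let $\bar g$ be a smooth metric of the form \eqref{eq:metric},
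and let $\psi=\psi(X,\nu)$ be smooth and positive. Let $\mathcal J$ be a
compact set of spacelike jets. If the graph of $u\in C^\infty(B_1)$ solves
\eqref{eq:main} and $(x,u,Du)\in\mathcal J$ in $B_1$, then
\[
 \sup_{B_{1/2}}|A|\le C(n,\bar g,\psi,\mathcal J).
\]
\end{theorem}

The constant comes from a compactness argument and is not explicit. Three
lines of earlier work lie behind this estimate.

\emph{Curvature bounds in Lorentzian signature.}
Bayard \cite{Bay03} and Urbas \cite{Urbas} treated the Dirichlet problem in
Minkowski space. Urbas also proved an interior bound for affine boundary data.
Gerhardt \cite{Ger} constructed closed solutions between barriers, assuming
that a strictly convex ambient function exists. For entire solutions in
Minkowski space, curvature bounds are localized on compact caps cut off by
hyperplanes. No such cap contains a point of the convex hull of $\Lambda$,
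and for $n\ge3$ admissibility does not imply convexity. A different cutoff is
therefore needed.

\emph{Doubling and compactness.}
Building on Guan--Qiu \cite{GQ}, Qiu \cite{Qiu} showed in dimension three how
to spread a Hessian bound for the $\sigma_2$ equation out of a small ball.
Shankar--Yuan \cite{SY} produced the initial ball from almost everywhere twice
differentiability and Savin's theorem \cite{Savin}, and settled dimension
four.

\emph{Nonlinear comparison functions.}
The Pogorelov estimates of Chou--Wang \cite{CW} and Sheng--Urbas--Wang
\cite{SUW} are weighted by the gap to an admissible function. Li--Wu
\cite{LW} obtained such a function from an auxiliary Dirichlet problem and
proved the $\sigma_2$-Hessian estimate in all dimensions. Qiu--Yan treated
Euclidean scalar curvature \cite{QY1} and Hessian quotients \cite{QY2}; see
Han--Ma \cite{HM} for Euclidean curvature quotients. We take our plan from
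\cite{QY2}. There the comparison function stays admissible after a scalar
shift, its gap to the solution is uniformly positive, and the linearized error
of the gap decays as the Hessian grows. A directional Jacobi inequality then
suffices for a Pogorelov estimate.

Our argument consists of three steps.

\medskip
\noindent\textit{1. A comparison function built from the solution.}
In place of a Dirichlet problem we use
\[
 v(x)=\max_q\{u(x+\eps q)-\eps\xi^*(x,q)\},
\]
where $\xi^*$ is the Legendre transform in $p$ of a barrier $\xi(x,p)$ modeled
on the doubling test functions. Separation is then automatic. The work is to
prove that $v$ is uniformly strictly admissible once $D^2u$ is bounded on one
small ball. Sup-convolutions with variable kernels go back to Caffarelli
\cite{Caf}. Mollifications of the solution serve as comparison functions in
\cite{JLZ} and in the work cited there.

\medskip
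\noindent\textit{2. A Pogorelov estimate.}
The gap yields a cutoff $\eta$ with $L\eta\ge c-C/H$, where $L$ is the
linearized operator. The positive constant absorbs both the ambient curvature
and the unfavorable term in the Lorentzian Simons identity.

\medskip
\noindent\textit{3. A linear problem on the horizon.}
Approximate solutions could still collapse onto the past light cone of a point
of $\Lambda$. The generators of this cone form a hyperbolic space
$\mathbb H^{n-1}$, and the collapse is governed by the equation
$\Delta G=(n-1)G$ with boundary data $\cot\ell_y$. Condition
\eqref{eq:criterion} says that the Poisson integral of these data diverges.

\medskip
Section~\ref{sec:prelim} fixes the notation.
Sections~\ref{sec:seed}--\ref{sec:comparison} construct the comparison
function, and Sections~\ref{sec:jacobi}--\ref{sec:completion} prove
Theorem~\ref{thm:interior}. Sections~\ref{sec:approx}--\ref{sec:horizon} prove
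parts (i) and (ii) of Theorem~\ref{thm:main}, and Section~\ref{sec:non} proves
part (iii).

\section{Preliminaries}\label{sec:prelim}

To allow uniformly elliptic approximations, we work with
\begin{equation}\label{eq:F}
 F(A):=H-S=f,\qquad S=\sqrt{\psi^2+\theta|A|^2},\qquad \tfrac12\le\theta\le1,
\end{equation}
where $f$ is a smooth ambient function. The case $f=0$, $\theta=1$ is
\eqref{eq:main}. We prove Theorem~\ref{thm:interior} for $f=0$, uniformly in
$\theta$. In Sections~\ref{sec:prelim}--\ref{sec:completion}, a
\emph{solution} is a smooth solution of \eqref{eq:F} on $B_1$ with $f=0$ and
jets in $\mathcal J$. Constants $c,C>0$ may depend on $n,\bar g,\psi,\mathcal
J$, but not on $\theta$.

The function $F$ is concave and elliptic on all symmetric matrices. In an
orthonormal principal frame $E_i$,
\begin{equation}\label{eq:Fii}
 F^{ii}=1-\frac{\theta\kappa_i}{S}>0,\qquad
 \sum_iF^{ii}\kappa_i=f+\frac{\psi^2}{S}.
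\end{equation}
Put $L=F^{ij}\nabla_i\nabla_j$ and $Q=\sum_iF^{ii}\kappa_i^2$. If $h$ is the
second fundamental form and $\Phi$ is an ambient function, then on $\Sigma$
\begin{equation}\label{eq:restrict}
 \nabla^2\Phi=\bn^2\Phi+\nu(\Phi)\,h.
\end{equation}

For a spacelike jet, set $g(x,z,p)=\gamma(x,z)-p\otimes p$. For a function
$v(x)$, the form $\bn^2(v-t)$ at $(x,z)$, evaluated on vectors
$(e,Dv\cdot e)$, equals $D^2v+B(x,z,Dv)$ for a smooth symmetric matrix $B$.
The shape operator of a graph is $g^{-1}(D^2u+B)$ times a smooth positive
function of its jet.

Call $a\in\R^n$ a \emph{weight} if $\sum_i(1-a_i)^2\le\theta$. Then
$0\le a_i\le2$, and at most one entry is less than $1/4$. The vector
$(F^{ii})$ is a weight. For a symmetric form $Y$, the Cauchy--Schwarz
inequality gives
\[
 \mu_g(Y):=\tr_gY-\sqrt\theta\,|Y|_g=\min\sum_ia_iY(e_i,e_i),
\]
where the minimum is over weights and $g$-orthonormal bases. In particular,
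$\mu_g$ is monotone.

\begin{lemma}\label{lem:margin}
Every solution satisfies $|A|\le\sqrt2H$ and
\begin{equation}\label{eq:margin}
 \frac{c}{1+|D^2u|}\le\mu_g(D^2u+B)\le C.
\end{equation}
\end{lemma}

\begin{proof}
We have $H=S\ge\max\{\psi,\sqrt\theta|A|\}$. Hence
$H-\sqrt\theta|A|=\psi^2/(H+\sqrt\theta|A|)$ lies between $\psi^2/(2H)$ and
$\psi$.
\end{proof}

Fix a compact neighborhood $\mathcal J'$ of $\mathcal J$ consisting of
spacelike jets. We identify different tangent planes by a reflection, as is
done in Euclidean space in \cite{QY1}.

\begin{lemma}\label{lem:frame}
Let $(x,z,p),(x',z',p')\in\mathcal J'$ have sufficiently close base points.
There is a linear isometry $O$ from $g(x',z',p')$ to $g(x,z,p)$ with
\[
 |Oe-e|\le C_0\bigl(|(p-p')\cdot e|+(|x-x'|+|z-z'|)|e|\bigr),
\]
where $C_0\ge1$ depends only on $\bar g$ and $\mathcal J'$.
\end{lemma}

\begin{proof}
Let $\nu,\nu'$ be the future unit normals determined by $p,p'$ at $(x',z')$.
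The reflection
\[
 V\longmapsto V-\frac{2\ip V{\nu+\nu'}}{\ip{\nu+\nu'}{\nu+\nu'}}(\nu+\nu')
\]
sends $\nu'$ to $-\nu$, and the denominator is at most $-4$. For
$V=(e,p'\cdot e)$, the numerator is a bounded multiple of $(p-p')\cdot e$.
Project to $\R^n$ and compose with $g(x,z,p)^{-1/2}g(x',z',p)^{1/2}$.
\end{proof}

\section{A Hessian bound on a small ball}\label{sec:seed}

We follow the compactness argument of \cite{SY}. The scale-invariant
continuity estimate that it requires is proved by the method of Ishii--Lions
\cite{IL}.

\begin{lemma}\label{lem:holder}
Let $P$ be a quadratic polynomial, $u$ a solution, and $w=u-P$. If
$B_r(\bar x)\Subset B_1$ and $M=r^2+\osc_{B_r(\bar x)}w$, then
\[
 |w(x)-w(\bar x)|\le C_PM\bigl(|x-\bar x|/r\bigr)^{1/2}
 \qquad\text{in }B_r(\bar x).
\]
\end{lemma}

\begin{proof}
It suffices to show that, for a uniform $N$,
\[
 w(x)-w(y)-NM\Bigl(\frac{|x-y|}r\Bigr)^{1/2}
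 -\frac M{r^2}\bigl(|x-\bar x|^2+|y-\bar x|^2\bigr)\le0
\]
for $x,y\in\overline{B_r(\bar x)}$. Suppose this fails for a sequence of
solutions and balls with $N\to\infty$. The positive maximum is attained at
interior points $x\ne y$. Put
\[
 e=\frac{x-y}{|x-y|},\qquad
 T=NMr^{-1/2}|x-y|^{-3/2}\ge\frac{NM}{3r^2}\ge\frac N3.
\]
Both $Dw(x)$ and $Dw(y)$ are within $2M/r$ of $\frac12T(x-y)$, whose length is
at least $NM/(3r)$. Since $Dw$ is bounded, $r\le M/r\le C/N$. Along a
subsequence, the jets of $u$ at $x$ and $y$ thus have a common limit, with
metric $g$. We may also assume that $e$ and $\theta$ converge.

For $X=D^2u(x)/T$ and $Y=D^2u(y)/T$, the second derivative test gives
\[
 X(a,a)-Y(b,b)\le\tfrac12|a-b|^2-\tfrac34((a-b)\cdot e)^2
 +o(1)(|a|^2+|b|^2).
\]
Take $b=0$. Then $X$ is bounded above, and so is bounded by
\eqref{eq:margin}. A subsequential limit, still called $X$, satisfies
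$\mu_g(X)\ge0$ and $X(e,e)\le-1/4$.

Now take $a=Rb$, where $R$ is the $g$-orthogonal reflection with $Re=-e$.
Since $Rb-b$ is parallel to $e$, we get $Y\ge X'+E-o(1)I$, where
$X'=R^TXR$ and $E(b,b)=|Rb-b|^2/4$. The upper bound in \eqref{eq:margin}
yields $\mu_g(X'+E)\le0$. On the other hand, $\mu_g(X')\ge0$ and
$\mu_g(E)\ge0$. As $X'(e,e)<0<E(e,e)$, the triangle inequality for $|X'+E|_g$
is strict. Hence $\mu_g(X'+E)>0$, a contradiction.
\end{proof}

We use Savin's theorem \cite[Theorem~1.1]{Savin} in the following form. Let
$\mathcal F(Y,p,z,x)$ be nondecreasing in $Y$ for small $|p|,|z|$, with
$\mathcal F(0,0,0,x)=0$. Suppose it is uniformly elliptic and bounded in $C^2$
in a fixed neighborhood of $\{(0,0,0,x)\}$. Then every solution in $B_1$ with
sufficiently small supremum norm is bounded in $C^2(B_{1/2})$. Both constants
depend only on $n$ and these data.

\begin{proposition}\label{prop:seed}
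Every sequence of solutions $u_j$, with parameters $\theta_j$, has a
subsequence whose Hessians are uniformly bounded on a fixed ball
$B_{2r}(x_*)\subset B_{1/8}$.
\end{proposition}

\begin{proof}
We may assume $u_j\to u$ uniformly and $\theta_j\to\theta_\infty$. For any
solution $v$,
\[
 0<e^{\varphi}H=\partial_i\Bigl(\frac{\gamma^{ik}v_k}
 {(1-|Dv|_\gamma^2)^{1/2}}\Bigr)+O(1).
\]
Integration and Lemma~\ref{lem:margin} give $\int_{B_{1/4}}|D^2u_j|\le C$.
Thus $Du\in BV(B_{1/4})$. By \cite[Sections~6.1 and 6.4]{EG}, there are
$x_*\in B_{1/8}$ and a quadratic polynomial $P$ such that $w=u-P$ satisfies
\begin{equation}\label{eq:L1}
 \int_{B_R(x_*)}|w|=o(R^{n+2}).
\end{equation}

Fix $\eps>0$. Let $\bar x$ maximize $(R-|x-x_*|)^n|w|$ on $B_R(x_*)$, and
suppose the maximum is at least $\eps R^{n+2}$. With $r=(R-|\bar x-x_*|)/2$,
we have $|w|\le2^n|w(\bar x)|$ on $B_r(\bar x)$ and
$\eps r^2\le|w(\bar x)|$. Lemma~\ref{lem:holder} passes to the limit and gives
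$|w|\ge|w(\bar x)|/2$ on $B_{c_\eps r}(\bar x)$. This contradicts
\eqref{eq:L1} for small $R$. Hence $w=o(|x-x_*|^2)$.

Touching $u_j$ by vertical translates of $P\pm\eps|x-x_*|^2$ now shows that
the jet of $P$ at $x_*$ lies in $\mathcal J$, and that $P$ satisfies the
equation with parameter $\theta_\infty$ at $x_*$. The functions
$w_j(x)=R^{-2}(u_j-P)(x_*+Rx)$ solve elliptic equations
$\mathcal F_{R,\theta_j}=0$ that depend smoothly on $(R,\theta)$. The operator
$\mathcal F_{0,\theta_\infty}$ involves only the Hessian, vanishes at $0$, and
is strictly elliptic there. By the implicit function theorem,
$\mathcal F_{R,\theta}=0$ has a solution $\bar w_{R,\theta}$ with zero
boundary values, which tends to $0$ in $C^{4,1/2}(\overline B_1)$ as
$(R,\theta)\to(0,\theta_\infty)$. Fix $R$ small. For large $j$, Savin's
theorem applies to $w_j-\bar w_{R,\theta_j}$ and bounds $D^2u_j$ on
$B_{R/2}(x_*)$.
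\end{proof}

\section{A nonlinear comparison and uniform separation}\label{sec:comparison}

We now turn the bound on a small ball into a gap that is positive on all of
$B_{1/2}$.

\begin{proposition}\label{prop:comparison}
Let $u$ be a solution with $|D^2u|\le M$ on $B_{2r}(x_*)\subset B_{1/8}$, and
put $D=B_{3/4}(x_*)$. There is $w\in C(\overline D)$ with
\begin{equation}\label{eq:separation}
 |w|\le C,\qquad w\ge c\ \text{ in }B_{1/2},\qquad
 w<0\ \text{ on }\partial D.
\end{equation}
At each point of $D$, it is touched from below by a smooth function $\tilde w$
that satisfies, at that point,
\begin{equation}\label{eq:Lw}
 |\nabla\tilde w|\le C,\qquad
 L\tilde w\ge c-C\sum_iF^{ii}\tilde w_i^2-\frac CH.
\end{equation}
Here the constants also depend on $r$ and $M$.
\end{proposition}

\begin{proof}
\noindent\textit{Step 1. Definition and separation.}
Let $K$ bound $|p|$ on $\mathcal J$, put $\lambda=15C_0^2$, and define
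\[
 \Psi(x,p)=\frac12\Bigl(\frac49-|x-x_*|^2\Bigr)
 +\delta\exp\Bigl[\lambda\Bigl(\frac{|p|^2}2
 +\frac{K+1}r(x-x_*)\cdot p\Bigr)\Bigr],\qquad \xi=e^{N\Psi}.
\]
We choose $\delta$ small, then $N$ large, and then $\eps$ small. In
Steps 1--3, unprimed constants are independent of $\delta,N,\eps$. Primed
constants may depend on $\delta$ and $N$, but not on $\eps$.

The function $\xi(x,\cdot)$ is superlinear and has positive definite Hessian.
Its Legendre transform $\xi^*(x,q)$ is therefore smooth and superlinear. Fix
$R'$ such that $\xi^*(x,q)>\xi^*(x,0)+K|q|$ for $|q|\ge R'$ and
$x\in\overline D$. For $\eps R'<1/8$, set
\begin{equation}\label{eq:v}
 v(x)=\max_{|q|\le R'}\{u(x+\eps q)-\eps\xi^*(x,q)\},\qquad w=v-u-\eps.
\end{equation}
Every maximizer has $|q|<R'$. We claim that
\[
 \min_{|p|\le K}\xi(x,p)\le\frac{v-u}\eps\le\max_{|p|\le K}\xi(x,p).
\]
Indeed, $u(x+\eps q)-u(x)=\eps\,\bar p\cdot q$ for some $|\bar p|\le K$, which
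gives the upper bound. For the lower bound, take $q=\xi_p(x,p_0)$, where $p_0$
is the minimizer; then $\bar p\cdot q\ge p_0\cdot q$. On $B_{1/2}$ we have
$|x-x_*|\le5/8<2/3$, so $\Psi\ge c$. On $\partial D$ we have $\Psi<0$ for
$|p|\le K$ and small $\delta$. This proves \eqref{eq:separation} once the
parameters are fixed.

\medskip
\noindent\textit{Step 2. Support functions.}
Fix $\bar x\in D$ and a maximizer $\bar q$. Put $y=\bar x+\eps\bar q$,
$p=Du(y)$, and $U=D^2u(y)$. The derivatives of $\xi$ and $\Psi$ below are
taken at $(\bar x,p)$. Set
\[
 \tau=\eps N\xi\in[c'\eps,C'\eps],\qquad P=p+\frac{K+1}r(\bar x-x_*).
\]
For a number $\alpha\in[c\delta,C\delta]$, we have
\begin{equation}\label{eq:Psi}
 \begin{gathered}
 \Psi_p=\alpha P,\qquad \Psi_{pp}=\alpha(I+\lambda P\otimes P),\\
 |\Psi_x+\bar x-x_*|+|\Psi_{xp}|\le C\alpha,\qquad |\Psi_{xx}|\le C.
 \end{gathered}
\end{equation}
Maximality gives $\bar q=\xi_p$ and $U\le(\eps\xi_{pp})^{-1}$. Since
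$\eps\xi_{pp}\ge\tau(\alpha I+N\alpha^2P\otimes P)$, it follows that
\begin{equation}\label{eq:U}
 U\le\frac I{\tau\alpha},\qquad U(P,P)\le\frac1{N\tau\alpha^2},\qquad
 |U|\le\frac{C'}\eps.
\end{equation}
The last bound uses $\tr_gU\ge-C$.

For $0<s\le1$, let $q(x)=\xi_p(x,p+sU(x-\bar x))$ and
\[
 \tilde v(x)=u(x+\eps q(x))-\eps\xi^*(x,q(x)).
\]
This function touches $v$ from below at $\bar x$. For a vector $e$, write
$\pi=Ue$ and $\dot q=\xi_{px}e+s\xi_{pp}\pi$. Differentiating with the help of
$\xi^*(x,\xi_p)=p\cdot\xi_p-\xi$, we find at $\bar x$ that
$D\tilde v=p+\tau\Psi_x$ and
\begin{equation}\label{eq:D2v}
 \begin{aligned}
 D^2\tilde v(e,e)={}&U(e,e)+\eps^2U(\dot q,\dot q)\\
 &+\eps\bigl[\xi_{xx}(e,e)+2\xi_{xp}(e,\pi)
 +(2s-s^2)\xi_{pp}(\pi,\pi)\bigr].
 \end{aligned}
\end{equation}

\medskip
\noindent\textit{Step 3. Strict admissibility.}
Let $g,B$ be evaluated at $(y,u(y),p)$, and $\tilde g,\tilde B$ at
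$(\bar x,u(\bar x),D\tilde v)$. These jets differ by at most $C\tau$, and
their base points by at most $C\tau\alpha$. We claim that, for a suitable $s$,
\begin{equation}\label{eq:strict}
 \mu_{\tilde g}(D^2\tilde v+\tilde B)\ge\tau.
\end{equation}
Take a $\tilde g$-orthonormal basis $e_i$ and a weight $a$, numbered so that
$a_i\ge1/4$ for $i\ge2$. Put
\[
 \mathcal M=\sum_ia_i(D^2\tilde v+\tilde B)(e_i,e_i),\qquad
 \pi_i=Ue_i,\qquad d_i=\Psi_x\cdot e_i+\alpha P\cdot\pi_i.
\]
Lemma~\ref{lem:frame} gives a $g$-orthonormal basis $\hat e_i=e_i+\Delta_i$
with $|\Delta_i|\le C_0\tau|\Psi_x\cdot e_i|+C\tau\alpha$. By \eqref{eq:U} and
\eqref{eq:margin},
\begin{gather}
 U(e_i,e_i)\ge U(\hat e_i,\hat e_i)-2|\pi_i||\Delta_i|
 -\frac{|\Delta_i|^2}{\tau\alpha},\label{eq:frame-error}\\
 \sum_ia_i(U+B)(\hat e_i,\hat e_i)\ge\frac c{1+|U|}.\label{eq:at-y}
\end{gather}

Suppose first that $U$ has an eigenvalue below $-\eps^{-1/2}$. Since
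$\tr_gU\ge-C$, it also has one above $c\eps^{-1/2}$. The plane spanned by the
two eigenvectors meets the span of $e_2,\dots,e_n$ nontrivially, so
$\sum_ia_i|\pi_i|^2\ge c/\eps$. For $e=e_i$ we have
$\eps^2|U(\dot q,\dot q)|\le C'\eps(1+s^2|\pi_i|^2)$, while
$(2s-s^2)\xi_{pp}\ge c'sI$. Fix $s$ small, depending on $\delta$ and $N$. Then
\eqref{eq:D2v}, \eqref{eq:frame-error} and \eqref{eq:at-y} give
\[
 \mathcal M\ge\eps\Bigl(c'\sum_ia_i|\pi_i|^2-C'\Bigr)\ge\tau
\]
for small $\eps$.

Suppose now that $U\ge-\eps^{-1/2}I$, and take $s=1$. For $e=e_i$, we have
$\eps^2U(\dot q,\dot q)\ge-C'\eps^{3/2}(1+|\pi_i|^2)$. By \eqref{eq:Psi}, the
second line of \eqref{eq:D2v} is at least
\[
 \tau\Bigl(Nd_i^2+\frac{3\alpha}4|\pi_i|^2
 +\lambda\alpha(P\cdot\pi_i)^2-C\Bigr).
\]
Using $|\Psi_x\cdot e_i|\le|d_i|+\alpha|P\cdot\pi_i|$ and $\lambda=15C_0^2$,
we bound the loss in \eqref{eq:frame-error} by
\[
 \frac{\tau\alpha}4|\pi_i|^2+\frac{5|\Delta_i|^2}{\tau\alpha}
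 \le\tau\Bigl(\frac\alpha4|\pi_i|^2+\frac\lambda\alpha d_i^2
 +\lambda\alpha(P\cdot\pi_i)^2+C\Bigr).
\]
Thus, for $N\ge C/\delta$ and small $\eps$,
\begin{equation}\label{eq:key}
 \mathcal M\ge\frac c{1+|U|}
 +\tau\sum_ia_i\Bigl(\frac N2d_i^2+\frac\alpha4|\pi_i|^2\Bigr)-C\tau.
\end{equation}
Assume $\mathcal M<\tau$. Then \eqref{eq:key} implies
\[
 |U|\ge c/\tau,\qquad
 |\pi_i|\le C\delta^{-1/2},\quad |d_i|\le C\delta^{1/2}\quad(i\ge2).
\]
For small $\eps$ the first bound exceeds $M$. Hence $y\notin B_{2r}(x_*)$, so
$|\bar x-x_*|\ge r$ and $P\cdot(\bar x-x_*)\ge r$. The other two bounds and
\eqref{eq:Psi} give $|(\bar x-x_*)\cdot e_i|\le C\delta^{1/2}$ for $i\ge2$.
Write $P=\sum_iP^ie_i$. Once $\delta$ is small, we must have $|P^1|\ge c$.

All entries $U(e_i,e_j)$ other than $U(e_1,e_1)$ are bounded by
$C\delta^{-1/2}$. Since $|U|\ge c/\tau$ and $U\ge-\eps^{-1/2}I$, we obtain
$U(e_1,e_1)\ge c/\tau$, and then $U(P,P)\ge c/\tau$, for small $\eps$. This
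contradicts \eqref{eq:U} if $N\ge C\delta^{-2}$. Hence \eqref{eq:strict}
holds.

\medskip
\noindent\textit{Step 4. The linearized inequality.}
All parameters are now fixed, and $D\tilde v$ and $D^2\tilde v$ are bounded at
$\bar x$. Let $\Phi=\tilde v(x)-t-\eps$ and $\tilde w=\Phi|_\Sigma$. By
Lemma~\ref{lem:frame}, there is an orthonormal basis $E_i'$ of $\ker d\Phi$ at
$(\bar x,u(\bar x))$ with $|E_i'-E_i|\le C|\tilde w_i|$ in coordinates. Since
$(F^{ii})$ is a weight, \eqref{eq:strict} gives
$\sum_iF^{ii}\bn^2\Phi(E_i',E_i')\ge c$. By \eqref{eq:Fii} and
\eqref{eq:restrict},
\[
 L\tilde w=\sum_iF^{ii}\bn^2\Phi(E_i,E_i)+\frac{\psi^2}H\nu(\Phi)
 \ge c-C\sum_iF^{ii}|\tilde w_i|-\frac CH.
\]
Young's inequality yields \eqref{eq:Lw}.
\end{proof}

\section{A directional Jacobi inequality in Lorentzian signature}
\label{sec:jacobi}

The next lemma adapts \cite[Lemma~6.1]{QY2}. We keep $f$ for use in
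Section~\ref{sec:approx}. Let $\mathcal I=\{i>1:\kappa_i\ge-\kappa_1/2\}$.

\begin{lemma}\label{lem:jacobi}Let $\Sigma$ solve \eqref{eq:F} with jets in $\mathcal J$. Suppose that a
$C^2$ function $b$ touches $\log\kappa_1$ from above at a point where
$\kappa_1\ge1$. Then, at that point,
\begin{equation}\label{eq:jacobi}
 Lb\ge Q+\frac14\sum_{i\in\mathcal I}F^{ii}b_i^2
 -\sum_{i\notin\mathcal I}F^{ii}b_i^2
 -f\kappa_1-C\Bigl(1+\frac{|\nabla b|}{\kappa_1}\Bigr),
\end{equation}
where $C$ also depends on $f$.
\end{lemma}

\begin{proof}
From $\sqrt\theta|A|\le H-f$ we get $|A|\le C\kappa_1$. Write
$h_{ijk}=\nabla_kh_{ij}$. The Codazzi, Gauss and Ricci identities give
\begin{equation}\label{eq:commute}
 h_{ijk}=h_{ikj}+O(1),\qquad
 h_{11ii}=h_{ii11}+\kappa_1\kappa_i^2-\kappa_1^2\kappa_i+O(\kappa_1).
\end{equation}
Let $m$ be the multiplicity of $\kappa_1$. The tensor $e^bI-A$ is nonnegative
nearby and vanishes on the top eigenspace at the point. Hence
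$h_{pqi}=\kappa_1b_i\delta_{pq}$ for $p,q\le m$. Along the geodesic with
velocity $E_i$ and parameter $s$, evaluate this tensor, in a parallel frame,
on $E_1+s\sum_{p>m}h_{1pi}E_p/(\kappa_1-\kappa_p)$. As in
\cite[Lemma~5]{BCD}, this gives
\begin{equation}\label{eq:contact}
 \kappa_1(b_{ii}+b_i^2)\ge h_{11ii}
 +2\sum_{p>m}\frac{h_{1pi}^2}{\kappa_1-\kappa_p}.
\end{equation}
Differentiate $H-S=f$ twice in the direction $E_1$. Since
$S_1^2\le\psi_1^2+\theta\sum_ih_{ii1}^2$, we obtain
\[
 \sum_iF^{ii}h_{ii11}\ge\frac{2\theta}S\sum_{p>1}h_{1p1}^2
 +\frac\psi S\psi_{11}+f_{11}.
\]
Here $|f_{11}|\le C\kappa_1$,
$|\psi_{11}|\le C\kappa_1(\kappa_1+|\nabla b|)$, and $S\ge\kappa_1/\sqrt2$.

Contract \eqref{eq:contact} with $F^{ii}$, discarding the terms with $i\ne1$
in the double sum. Using \eqref{eq:Fii}, \eqref{eq:commute} and
$F^{pp}-F^{11}=\theta(\kappa_1-\kappa_p)/S$, we find
\[
 Lb\ge Q+\sum_{p>m}\frac{2F^{pp}h_{1p1}^2}{\kappa_1(\kappa_1-\kappa_p)}
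 -\sum_iF^{ii}b_i^2-f\kappa_1-C\Bigl(1+\frac{|\nabla b|}{\kappa_1}\Bigr).
\]
As $h_{1p1}=0$ for $2\le p\le m$, the first sum is at least
$\frac43\sum_{p\in\mathcal I}F^{pp}(h_{1p1}/\kappa_1)^2$. Finally,
$h_{1p1}/\kappa_1=b_p+O(1)$, so this is at least
$\frac54\sum_{p\in\mathcal I}F^{pp}b_p^2-C$.
\end{proof}

\section{Completion of the interior curvature estimate}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:interior}, uniformly in $\theta$]
If the estimate fails, there are solutions with
$\sup_{B_{1/2}}|A|\to\infty$. By Proposition~\ref{prop:seed}, a subsequence
satisfies the hypothesis of Proposition~\ref{prop:comparison} with fixed $r$
and $M$. It suffices to bound the curvature of such solutions.

Put $\eta=e^{C_1w}-1$ and $\tilde\eta=e^{C_1\tilde w}-1$, where $C_1$ is the
constant $C$ in \eqref{eq:Lw}. At contact points,
\[
 |\nabla\tilde\eta|\le C,\qquad L\tilde\eta\ge c-C/\kappa_1.
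\]
For $\beta\ge4$, the function $\eta_+^\beta\kappa_1$ has a positive maximum at
some $\bar x\in D$. Suppose $\kappa_1(\bar x)\ge1$. For a suitable constant
$b_0$, the function $b=b_0-\beta\log\tilde\eta$ touches $\log\kappa_1$ from
above at $\bar x$. There
\[
 Lb=-\frac\beta\eta L\tilde\eta+\frac1\beta\sum_iF^{ii}b_i^2,\qquad
 |\nabla b|\le\frac{C\beta}\eta.
\]
If $i\notin\mathcal I$, then $|\kappa_i|\ge\kappa_1/2$. Hence
$\sum_{i\notin\mathcal I}F^{ii}b_i^2\le C\beta^2Q/(\eta\kappa_1)^2$. Since
$\eta$ is bounded, Lemma~\ref{lem:jacobi} with $f=0$ gives
\[
 0\ge\Bigl(1-\frac{C\beta^2}{(\eta\kappa_1)^2}\Bigr)Q
 +\frac\beta\eta\Bigl(c-\frac C{\eta\kappa_1}-\frac C\beta\Bigr).
\]
Fix $\beta$ so that $C/\beta\le c/2$. Then $\eta\kappa_1\le C$ at $\bar x$.
This also holds if $\kappa_1(\bar x)<1$. Thus $\eta_+^\beta\kappa_1\le C$ in
$D$, and \eqref{eq:separation} bounds $\kappa_1$ on $B_{1/2}$. The conclusion
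follows from $|A|\le\sqrt2\,n\kappa_1$.
\end{proof}

\section{Gradient bound and approximate solutions}\label{sec:approx}

From now on $\psi$ is a positive constant. A \emph{time function} is a smooth
function with timelike gradient that increases toward the future. The
following estimate is of the type proved in \cite{Bartnik,Bay06,Ger}. We need
it uniformly in $\theta$.

\begin{lemma}\label{lem:gradient}
Let $T$ be a time function, $\mathcal C$ a compact set, and $\Sigma$ a
spacelike hypersurface without boundary that solves \eqref{eq:F}. If
$\Sigma\cap\{T\ge0\}$ is a compact subset of $\mathcal C$, then
$T^\beta\nu(T)\le C$ on it. Here $\beta$ and $C$ depend only on
$n,\bar g,\mathcal C,T,\psi,f$.
\end{lemma}

\begin{proof}
Put $\Theta=\nu(T)\ge c$. Then $\nabla T=\bn T+\Theta\nu$ and
$\Theta^2-C\le|\nabla T|^2\le\Theta^2$. The frame $(\nu,E_i)$ is the image of
a bounded frame under a boost with eigenvalues $e^{\pm\rho},1,\dots,1$, where
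$1\le e^\rho\le C\Theta$. Thus $\nu$, $E_i$, and also $\nu\wedge E_i$, are
$O(\Theta)$ in a fixed Riemannian metric. In particular,
$\bar R(\nu,E_i,E_i,\nabla T)=O(\Theta^3)$. Differentiating $\Theta$ twice and
using the Codazzi equation and \eqref{eq:F}, we get
\[
 \Theta_i=\kappa_iT_i+O(\Theta^2),\qquad
 \frac{L\Theta}\Theta\ge Q-C\Theta\sqrt Q-C\Theta^2,\qquad
 LT\ge-C\Theta^2.
\]
At a positive maximum of $T^\beta\Theta$, set $m=\beta/T\ge c\beta$. Then
$\Theta_i=-m\Theta T_i$ and
\begin{equation}\label{eq:gradmax}
 0\ge Q-C\Theta\sqrt Q-C(1+m)\Theta^2
 -(1+\beta^{-1})m^2\Theta^2F^{nn}.
\end{equation}
Suppose that $\Theta$ is large there. Some $i$ has
$|T_i|\ge\Theta/\sqrt{2n}$, so $\kappa_n\le\kappa_i\le-(m-C)\Theta$. For
large $\beta$, this gives $F^{nn}\ge1$. By \eqref{eq:Fii},
$\sum_{i<n}F^{ii}\kappa_i\ge F^{nn}|\kappa_n|-C$. The Cauchy--Schwarz
inequality, used as in \cite[Lemma~1.1]{GS}, yields
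\[
 Q\ge F^{nn}\kappa_n^2+\frac{(F^{nn}|\kappa_n|-C)^2}{(n-1)F^{nn}}
 \ge\Bigl(1+\frac1n\Bigr)(m-C)^2\Theta^2F^{nn}.
\]
Dividing \eqref{eq:gradmax} by $Q$ now gives $0\ge1/(n+1)-C/\beta$, which is
false for large $\beta$. Hence $\Theta\le C$ at the maximum.
\end{proof}

Write $x=(x_0,x')$. The map $X=x_0^{-1}(x',\cos t,\sin t)$ is a local isometry
of AdS onto the quadric $\ip XX=-1$ in $\R^{n,2}$. A linear function
$l=\ip XV$ satisfies
\begin{equation}\label{eq:linear}
 \bn^2l=l\,\bar g,\qquad \ip{\bn l}{\bn l}=\ip VV+l^2.
\end{equation}
For $e=(e_0,e')\in\R^{n+1}$ with $|e|<1$, the functions
\begin{equation}\label{eq:umbilic}
 b_e^\pm(x)=\pm\arccos(x\cdot e)
\end{equation}
are smooth on $S^n$ and satisfy $|Db_e^\pm|<1$. They converge uniformly to
$\pm d(\cdot,y)$ as $e\to y\in S^n$. Their graphs in AdS are level sets of
linear functions. By \eqref{eq:linear}, these graphs are umbilic with
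principal curvatures $\pm e_0/\sqrt{1-|e|^2}$.

To avoid boundary estimates, we solve a penalized equation on the whole
sphere.

\begin{proposition}\label{prop:approx}
Let $\phi$ be $1$-Lipschitz and $0<\delta<1/4$. There is
$u^\delta\in C^\infty(S^n)$ with $|Du^\delta|<1$ and
$|u^\delta-\phi|\le4\delta$ on $S^{n-1}$, whose graph over $\{x_0>2\delta\}$
solves \eqref{eq:F} in AdS with $f=0$ and $\theta=1-\delta$.
\end{proposition}

\begin{proof}
Extend $\phi$ to a $1$-Lipschitz function on $S^n$, and choose a smooth
$\bar\phi$ with $|\bar\phi-\phi|\le\delta$. Let $\varrho>0$ be smooth on $S^n$
and equal to $x_0$ on $\{x_0\ge\delta\}$. Let $\chi\ge0$ be smooth and vanish
exactly on $\{x_0\ge2\delta\}$. In the metric $\varrho^{-2}(g_{S^n}-dt^2)$,
consider
\begin{equation}\label{eq:penalty}
 F[u]=J\chi\,(u-s\bar\phi)-(1-s)\psi\quad\text{on }S^n,\qquad 0\le s\le1.
\end{equation}
Here $J$ is a large constant and $F[u]$ denotes $F(A)$ for the graph of $u$.
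For $s=0$, the function $u=0$ is a solution. Time translations are isometries,
so the linearization has zeroth-order coefficient $-J\chi$ and is invertible.
It remains to prove a priori estimates for $s>0$.

Fix $y\in S^{n-1}$. From \eqref{eq:umbilic}, choose $b^+$ totally geodesic and
$b^-$ with principal curvatures $\psi$, such that
$|b^\pm\mp d(\cdot,y)|\le\delta$. On $\{x_0\ge\delta\}$ we have
$F[b^+]=-\psi$ and $F[b^-]>0$. Let $x$ maximize $u-b^+$. There
\[
 J\chi\,(u-s\bar\phi)\le F[b^+]+(1-s)\psi.
\]
If $x_0\ge\delta$, the right side is negative, so $u(x)<s\bar\phi(x)$. If
$x_0\le\delta$, then $\chi$ is bounded below, so
$u(x)\le s\bar\phi(x)+\delta$ for $J$ large, independently of $y$ and $s$. In
both cases
\[
 u(y)\le u(x)-b^+(x)+b^+(y)\le s\phi(x)-d(x,y)+4\delta\le s\phi(y)+4\delta.
\]
At a minimum of $u-b^-$ we have $J\chi\,(u-s\bar\phi)\ge F[b^-]$, and the same
reasoning gives $u(y)\ge s\phi(y)-4\delta$. Since $|Du|<1$, the height is
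bounded on $S^n$.

Lemma~\ref{lem:gradient}, with $T=t+C$, gives $|Du|\le1-c(\delta)$. At a
maximum of $\kappa_1$, Lemma~\ref{lem:jacobi} with constant $b$ shows that
either $\kappa_1<1$ or $(1-\sqrt\theta)\kappa_1^2\le Q\le C(\delta)\kappa_1$.
This bounds $D^2u$. The Evans--Krylov and Schauder estimates complete the
continuity method.
\end{proof}

\section{Separation from the horizon and existence}\label{sec:horizon}

Fix $y\in S^{n-1}$ and write $\ell=\ell_y$. By an isometry, we may assume
$y=(0,\dots,0,1)$ and $\phi(y)=0$. The function $\ell$ is upper
semicontinuous, and it equals $\pi$ somewhere only if $\phi(-y)=-\pi$, in
which case $\ell\equiv\pi$. Thus $\max\ell<\pi$ if \eqref{eq:criterion} holds.
The same is true if $\phi$ is the boundary value of an entire graph.

With $x=(x_0,x'',x_n)$, use the linear coordinates
\[
 Z=\frac{(x'',\sin t)}{x_0}\in\R^{n-1,1},\qquad
 s=\frac{\cos t+x_n}{2x_0},\qquad q=\frac{\cos t-x_n}{x_0},
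\]
in which $\ip XX=\ip ZZ-2sq$. The past light cone
$\mathcal N=\{t=-d(x,y)\}\subset\mathrm{AdS}$ lies in $\{q=0\}$. Its point
over $x=y\cos d+\omega\sin d$, where $\omega=(\omega_0,\omega'',0)$ is a unit
vector with $\omega_0>0$, has
\begin{equation}\label{eq:cone}
 Z=z:=\frac{(\omega'',-1)}{\omega_0}\in\mathbb H,\qquad
 s=\frac{\cot d}{\omega_0}.
\end{equation}
Here $\mathbb H$ is the past unit hyperboloid in $\R^{n-1,1}$.

Put $\hat\zeta=(\zeta,-1)$, normalize $d\zeta$ to have mass one, and define
\[
 \mathcal P[a](z)=\int_{S^{n-2}}
 \bigl(-\ip z{\hat\zeta}\bigr)^{1-n}a(\zeta)\,d\zeta.
\]
Direct differentiation gives the first identity below, and Lorentz invariance
gives the second:
\begin{equation}\label{eq:poisson}
 \Delta_{\mathbb H}\mathcal P[a]=(n-1)\mathcal P[a],\qquad
 \mathcal P[\hat\zeta](z)=z.
\end{equation}
In particular, $\mathcal P[1]=1/\omega_0$. So $\omega_0\mathcal P$ has the
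probability kernel $\omega_0^n(1-\omega''\cdot\zeta)^{1-n}$. For continuous
$a$, it follows that $\omega_0\mathcal P[a]\to a(\zeta)$ as
$\omega''\to\zeta$.

\begin{proposition}\label{prop:horizon}
Assume \eqref{eq:criterion}. If $u$ is the uniform limit of a sequence
$u^{\delta_j}$ with $\delta_j\to0$, then $u>u^-$ on $S^n_+$.
\end{proposition}

\begin{proof}
The function $u$ is $1$-Lipschitz with boundary value $\phi$. Hence $u\ge u^-$,
and $q\ge0$ on its graph $\Sigma$ over $S^n_+$. Suppose that, for some $y$,
the graph $\Sigma$ contains a point $(z_1,s_1)$ of $\mathcal N$.

The function $\cot\ell$ is lower semicontinuous, is bounded below, and has
infinite integral. By monotone convergence, there is a continuous
$a<\cot\ell$ such that $G=\mathcal P[a]-1$ satisfies $G(z_1)>s_1$. Note that
\begin{equation}\label{eq:G}
 \Delta_{\mathbb H}G-(n-1)G=n-1.
\end{equation}
We claim that $\mathcal K=\Sigma\cap\mathcal N\cap\{s\le G(z)\}$ is compact.
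On this set, $\cot d\le\omega_0G\le C$, so $d$ stays away from $0$. It stays
away from $\pi$ because $\phi(-y)>-\pi$. If $\omega''\to\zeta\in S^{n-2}$
along a sequence in $\mathcal K$, then any limiting value of $d$ satisfies
both $d\le\ell(\zeta)$ and $\cot d\le a(\zeta)<\cot\ell(\zeta)$, which is
impossible. This proves the claim.

Let $\mathcal U\subset\{-\pi<t<0,\ 2sq<1\}$ be a compact neighborhood of
$\mathcal K$. On it use the coordinates $(z,s,q)$ with $z=Z/\sqrt{1-2sq}$, so
that
\begin{equation}\label{eq:nullmetric}
 \bar g=(1-2sq)g_{\mathbb H}-2\,ds\,dq-\frac{(s\,dq+q\,ds)^2}{1-2sq}.
\end{equation}
Set
\[
 N=2\psi^2+2,\qquad W=G(z)-s,\qquad \Phi=q-\eps(e^{NW}-1).
\]
On the compact set $\Sigma\cap\partial\mathcal U\cap\{W\ge0\}$ we have $q>0$.
Hence $\Phi\ge0$ on $\Sigma\cap\partial\mathcal U$ for small $\eps$, whereas
$\Phi<0$ at $(z_1,s_1,0)$. Every minimum point of $\Phi$ on
$\Sigma\cap\mathcal U$ is therefore interior and satisfies
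\begin{equation}\label{eq:layer}
 0\le q<\eps(e^{NW}-1).
\end{equation}

We compute the curvature of the level sets of $\Phi$ at points of $\mathcal U$
satisfying \eqref{eq:layer}. All errors are uniform as $\eps\to0$. Put
$\tau=\eps Ne^{NW}$, and let $e_2,\dots,e_n$ be orthonormal for
$g_{\mathbb H}$. The kernel of $d\Phi$ is spanned by
$V_1=\partial_s-\tau\partial_q$ and $V_i=e_i+G_i\partial_s$, $i\ge2$. By
\eqref{eq:nullmetric}, for $i,j\ge2$,
\begin{gather*}
 \ip{\bn\Phi}{\bn\Phi}=-2\tau+O(\eps^2),\qquad
 \ip{V_1}{V_1}=2\tau+O(\eps^2),\\
 \ip{V_1}{V_i}=O(\eps),\qquad \ip{V_i}{V_j}=\delta_{ij}+O(\eps).
\end{gather*}
Thus $\Phi$ is a time function there. After changing each $V_i$ by $O(\eps)$,
the vectors $V_1/\sqrt{2\tau},V_2,\dots,V_n$ are orthonormal. The second
fundamental form of the level set is $-\bn^2\Phi/|\bn\Phi|$, and
\eqref{eq:linear} gives
\[
 -\bn^2\Phi=\tau\bigl(N\,dW\otimes dW+\bn^2W\bigr)-q\,\bar g.
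\]
Geodesics in $\mathcal N$ satisfy $\ddot z=|\dot z|^2z$ and
$\ddot s=|\dot z|^2s$. Hence $\bn^2W=\nabla^2_{\mathbb H}G-s\,g_{\mathbb H}$
on $T\mathcal N$. Consequently,
\begin{gather*}
 h_{11}=\frac{N+o(1)}{2\sqrt{2\tau}},\qquad h_{1i}=o(1),\\
 h_{ij}=\sqrt{\frac\tau2}\,
 \Bigl(G_{ij}-\Bigl(s+\frac q\tau\Bigr)\delta_{ij}+o(1)\Bigr).
\end{gather*}
By \eqref{eq:layer}, $s<G$ and $q/\tau<1/N$. Using \eqref{eq:G}, we find that
the level set has $H>0$ and
\[
 H^2-|A|^2=2h_{11}\sum_{i\ge2}h_{ii}+o(1)
 \ge\frac{(n-1)(N-1)}2+o(1)>\psi^2.
\]

Fix such an $\eps$. For large $j$, the minimum of $\Phi$ on the part of the
graph of $u^{\delta_j}$ in $\mathcal U$ is attained at an interior point. A
subsequence of these points converges to a point satisfying \eqref{eq:layer}.
At the minimum, the graph touches a level set of $\Phi$ from the future. Its
shape operator therefore dominates that of the level set, and $F(A)>0$ for
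large $j$. This contradicts Proposition~\ref{prop:approx}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)} and \textup{(ii)}]
The functions $u^\delta$ are $1$-Lipschitz and uniformly bounded, so some
sequence $u^{\delta_j}$ has a uniform limit $u$. Fix $\bar x\in S^n_+$. By
Proposition~\ref{prop:horizon}, we can choose $t_1$ with
$u^-(\bar x)<t_1<u(\bar x)$. For $\lambda<1$ close to $1$, the time function
\begin{equation}\label{eq:time}
 T=t-t_1-\arccos(\lambda\,x\cdot\bar x)
\end{equation}
is positive at $(\bar x,u(\bar x))$ and negative on $\Lambda$. For large $j$,
the part of the graph of $u^{\delta_j}$ over $S^n_+$ where $T\ge0$ thus lies
in a fixed compact subset of AdS. Lemma~\ref{lem:gradient} gives
$|Du^{\delta_j}|\le1-c$ near $\bar x$. Theorem~\ref{thm:interior}, which is
uniform in $\theta$, then bounds the Hessians near $\bar x$. The equations are
now uniformly elliptic there, and the Evans--Krylov and Schauder estimates
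give smooth convergence. Hence $u$ is an entire solution of \eqref{eq:main}.

Time translations are isometries. So the difference of two solutions solves a
linear, locally uniformly elliptic equation with no zeroth-order term. It
vanishes on the equator, and the strong maximum principle gives uniqueness.

If $\psi<\psi'$, then $u_{\psi'}-u_\psi$ has no interior maximum, by
ellipticity. Hence $u_{\psi'}<u_\psi$. To prove continuity, fix $\eps>0$. On
$\{x_0\le\eps\}$, any two solutions differ by at most $\pi\eps$. On
$\{x_0\ge\eps\}$, the coordinate $x_n$ has no critical point. For large $N$
and small $\eps'>0$, the functions $u_\psi\pm\eps'e^{Nx_n}$ are therefore a
strict subsolution and a strict supersolution there, for all parameters
$\psi'$ close enough to $\psi$. Comparison gives
$|u_{\psi'}-u_\psi|\le\pi\eps+\eps'e^N$. Thus $u_\psi$ is continuous in
$\psi$.

Suppose that $u_\psi(\bar x)$ has a limit greater than $u^-(\bar x)$ as
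$\psi\to\infty$. Then a fixed function of the form \eqref{eq:time} attains a
positive maximum on each graph, within a fixed compact set. At that point
\eqref{eq:restrict} gives $H\le C$, contradicting $H\ge\psi$. Hence the graphs
fill $\{u^-<t<u_0\}$.

Finally, a totally geodesic entire graph has the form $t_0+b_e^-$ with
$e_0=0$. Making $e_0$ slightly negative preserves its boundary value and
produces a strict subsolution for all small $\psi$. If the boundary value is
at most $\phi$, this subsolution lies below $u_\psi$, and so below $u_0$.
Letting $e_0\to0$ proves the last assertion.
\end{proof}

\section{Nonexistence}\label{sec:non}

When the Poisson integral of $\cot\ell_y$ converges, it becomes an obstruction
to every admissible graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(iii)}]
Let $\Sigma$ be an admissible entire graph with boundary value $\phi$, and
suppose that \eqref{eq:criterion} fails at $y$. We use the notation of
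Section~\ref{sec:horizon}. The function $\cot\ell$ is integrable; set
$G=\mathcal P[\cot\ell]$.

Since $|Du|<1$, the graph lies in $\{|t|<d(x,y)\}$, where $q>0$. This region
has the Poincar\'e coordinates $r=1/q>0$ and $\xi=Z/q\in\R^{n-1,1}$, with
\[
 \bar g=r^{-2}\bigl(dr^2+\ip{d\xi}{d\xi}\bigr).
\]
Locally, write $\Sigma$ as $\xi=(\xi',U(\xi',r))$. Its shape operator is
$r\tilde A-U_r(1-|DU|^2)^{-1/2}I$, where $\tilde A$ is the Minkowski shape
operator. Since $H>|A|$, the second fundamental form has positive trace on
every tangent hyperplane. Applied to the slices
$\Sigma_r\subset\R^{n-1,1}$ on which $r$ is constant, this gives
\begin{equation}\label{eq:slice}
 rk>\ip{\partial_r\xi}z.
\end{equation}
Here $z\in\mathbb H$ is the past unit normal of $\Sigma_r$, and $k$ is the
average of its principal curvatures with respect to the future normal $-z$.

If $\ell(\zeta)>0$, the lower endpoint of the corresponding null segment is
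represented by the null vector $(Z,s,q)=(\hat\zeta,\cot\ell(\zeta),0)$. By the
Lipschitz bound, its scalar product with each point of $\Sigma$ is
nonpositive. Hence
\begin{equation}\label{eq:support}
 \ip\xi{\hat\zeta}\le\cot\ell(\zeta)\qquad\text{on }\Sigma.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
 \ip\xi z+r\le G(z)\qquad
 \text{for all }(\xi,r)\in\Sigma\text{ and }z\in\mathbb H.
\end{equation}
If not, there are $\eps,R>0$ such that
\[
 E=\ip\xi z+r-G(z)-\eps\mathcal P[1](z)
  =r-\mathcal P\bigl[\cot\ell-\ip\xi{\hat\zeta}\bigr](z)-\frac\eps{\omega_0}
\]
has positive supremum over $(\Sigma\cap\{r\le R\})\times\mathbb H$. Both
subtracted terms in the last expression are nonnegative, by
\eqref{eq:support}. Along a maximizing sequence, $r$ thus stays away from $0$,
the point $z$ stays in a compact set, and $\ip\xi{\hat\zeta}$ is bounded in
$L^1(d\zeta)$. So $\xi$ is bounded, and the supremum is attained.

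At the maximum, $z$ is normal to $\Sigma_r$ and
$\ip{\partial_r\xi}z+1\ge0$. By \eqref{eq:slice}, $rk+1>0$. Choose an
orthonormal basis $e_i$ of $z^\perp$. Move $\xi$ along the geodesic of
$\Sigma_r$ with velocity $re_i$, and $z$ along the geodesic of $\mathbb H$
with velocity $e_i$. Averaging the second derivatives of $E$ over $i$ and
using \eqref{eq:poisson}, we obtain
\[
 0\ge r^2k+2r+\ip\xi z-G-\eps\mathcal P[1]=r(rk+1)+E>0.
\]
This contradiction proves \eqref{eq:claim}.

Fix $z\in\mathbb H$, and let $Y\in\mathcal N$ be the point with coordinates
$(Z,s,q)=(z,G(z),0)$. By \eqref{eq:claim},
\[
 \ip XY=\frac{\ip\xi z-G(z)}r\le-1\qquad\text{for all }X\in\Sigma.
\]
Since $\Sigma$ is entire, it has a point $X$ over the same $x\in S^n_+$ as
$Y$. Their time difference $t'=u(x)+d(x,y)$ lies in $(0,2\pi)$. Hence
$\ip XY=-1+(1-\cos t')/x_0^2>-1$, a contradiction.
\end{proof}

\end{document}
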